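\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\renewcommand{\rho}{\varrho}

\begin{document}
\title{A secondary term for totients and the oscillation of their multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V(x)$ count the values of Euler's function up to $x$, and let
$V_k(x)$ count those with exactly $k$ preimages. We prove asymptotic
formulas for both, with real-analytic periodic factors and relative error
$O((\log\log x)^{-0.48})$. They contain a negative secondary term of
relative size $(\log\log x)^{-0.4138\ldots+o(1)}$. We also disprove Ford's
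conjecture that $V_k(x)/V(x)$ has a limit. For infinitely many $k$, the
upper limit of this ratio exceeds $(\log k)^{1/27}$ times its lower limit.
\end{abstract}
\maketitle

\section{Introduction}

A totient is a value of Euler's function $\phi$. We write $\cV$ for the set
of totients and $A(v)=\#\{n:\phi(n)=v\}$ for the multiplicity of $v$. For a
set $\cS$ of positive integers put
\[
V_\cS(x)=\#\{v\le x:A(v)\in\cS\},\qquad V=V_{\mathbb N},\qquad V_k=V_{\{k\}}.
\]
We take up three questions.
\begin{enumerate}
\item[1.] How regular is the bounded factor in the size of $V(x)$?
\item[2.] How large is the error in the asymptotic formula for $V(x)$?
\item[3.] Do the totients of a given multiplicity have a limiting proportion?
\end{enumerate}

\subsection{The size of $V(x)$}
Let $\log_j$ be the $j$-fold logarithm. Put $h(y)=y\log y-y$, $h(0)=0$, and
\[
a_j=h(j+1)-h(j),\qquad F(z)=\sum_{j\ge1}a_jz^j .
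\]
Let $\rho=0.542598\ldots$ be the root of $F(\rho)=1$ in $(0,1)$, and let
$C=1/(2|\log\rho|)$. Throughout, $t=\log_2x$, and we define
$\theta=\theta(t)>0$ and $Z(t)$ by
\[
\theta\rho^{-\theta}=t,\qquad
Z(t)=\frac{\rho^{\theta(\theta+3)/2}\,(F'(\rho)t)^\theta}{\Gamma(\theta+1)} .
\]
Thus $\theta=2C(\log_3x-\log_4x)+O(1)$.

Bounds for $V(x)$ were given by Pillai \cite{Pi}, Erd\H os \cite{E},
Erd\H os and Hall \cite{EH}, Pomerance \cite{Pom}, and Maier and Pomerance
\cite{MP}. Ford \cite[Theorem 1]{F} found its order. By Stirling's formula
his result reads
\begin{equation}\label{ford}
V(x)\asymp xZ(t)/\log x .
\end{equation}
A recent preprint of OpenAI \cite{O} gives an asymptotic equivalent for
$V(x)$ and proves that $V(cx)\sim cV(x)$. Its coefficient is a bounded
function of a phase. No regularity of that function is asserted there, and
the error is $o(1)$. We obtain the following sharper statements.

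\begin{thm}\label{T1}
For each $\cS$ there is a function $P_\cS$ of period $1$, analytic in the
strip $|\Im\theta|<1.2$, such that, uniformly in $\cS$,
\[
V_\cS(x)=\frac{x}{\log x}\,Z(t)\Big(P_\cS(\theta)+O\Big(\frac1{\log_3x}\Big)\Big).
\]
The function $P=P_{\mathbb N}$ is positive on the real line.
\end{thm}

The same function gives a power saving in $t$. With
$\kappa=\frac12-2C\log F'(\rho)$ and $\sigma=\rho^{\theta(t)}$, let
\[
W_\cS(t)=\frac1{2\pi i}\int_{\sigma(1-0.9i)}^{\sigma(1+0.9i)}
\exp(tz+C\log^2z+\kappa\log z)\,P_\cS(-2C\log z)\,dz .
\]
We shall see that $W_\cS(t)=Z(t)(P_\cS(\theta)+O(1/\theta))$. Let $g_0=1$
and $g_j=\sum_{i=1}^ja_ig_{j-i}$, and put
\[
\alpha=\frac{1-a_1\rho}{1-a_1}=1.2879\ldots,\qquad
\mathfrak c=(1-a_1\rho)\prod_{j\ge2}\frac{(1-a_1\rho)g_j}{g_j-a_1g_{j-1}}
=0.72\ldots
\]

\begin{thm}\label{T2}
Uniformly in $\cS$,
\[
V_\cS(x)=\frac{x}{\log x}\Big(W_\cS(t)-\mathfrak c\,W_\cS(t/\alpha)
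+O\big(t^{-0.48}Z(t)\big)\Big).
\]
In particular, with $\delta=2C\log\alpha=0.4138\ldots$,
\[
V(x)=\frac{x}{\log x}\,W_{\mathbb N}(t)\big(1-(\log_2x)^{-\delta+o(1)}\big).
\]
\end{thm}

The last formula gives the sign and the exact exponent of the error after
the leading term.

\subsection{The ratios $V_k(x)/V(x)$}
Ford proved that $V_k(x)\gg_kV(x)$ whenever $k$ occurs as a multiplicity
\cite[Theorem 2]{F}, and that every $k\ge2$ occurs \cite{F2}. He
conjectured that $V_k(x)/V(x)$ tends to a limit for each $k\ge2$
\cite[Conjecture 1]{F}. By Theorem \ref{T1}, this ratio is
$P_{\{k\}}(\theta)/P(\theta)+O(1/\log_3x)$. The conjecture is false.

\begin{thm}\label{T3}
For infinitely many $k$,
\[
\limsup_{x\to\infty}\frac{V_k(x)}{V(x)}>
(\log k)^{1/27}\liminf_{x\to\infty}\frac{V_k(x)}{V(x)}>0 .
\]
\end{thm}

The proof does not exhibit a particular $k$. We also leave open whether
$P$ itself is nonconstant.

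\subsection{Heuristic arguments}
Suppose that the prime factors of $n$ have double logarithms
$u_0\ge u_1\ge\cdots$. The prime factors of $\phi(n)$ can typically be
regrouped into shifted primes of the same sizes in about $e^\ell$ ways,
where $\ell=-u_0+\sum_{j\ge1}a_ju_j$. This is the principle behind
\cite{MP} and \cite{F}. So adjoining a new largest prime to $n$ should give
a new totient of the same multiplicity, provided that the prime exceeds a
threshold which is linear in the $u_j$. As in \cite{O}, one must control
every preimage of a typical totient. We remove one prime at a time, and
this leads to an approximate equation $\Phi(z)\approx\Phi(z/\rho)/z$ for a
Laplace transform. Such equations, and their periodic factors, are familiar
from the work of Mahler \cite{M} and de Bruijn \cite{dB}. Since $a_1<1$,
the threshold sometimes lies below the previous prime. This produces the
secondary term.

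For Theorem \ref{T3} we weight $v$ by $A(v)^{1-\beta}$, with $\beta$ small.
The dominant preimages then consist of a dense cluster of primes, below a
chain whose double logarithms grow geometrically. The cluster has a scale
fixed by $\beta$, while the chain has a scale fixed by $x$. Their relative
position changes the total weight by a power of $\beta$.

Section 2 contains the sieve estimates, and Section 3 removes the largest
prime. The functional equation is solved in Section 4. Theorems \ref{T1}
and \ref{T2} are proved in Section 5, and Theorem \ref{T3} in Section 6.

\section{Preliminary lemmata}

The letters $p,q$ denote primes, and $P^+(n)$ is the largest prime factor
of $n$. We write $\Omega(n,X,Y)$ for the number of prime factors of $n$ in
$(X,Y]$, with multiplicity. Results of \cite{F} are numbered as in the
revised arXiv version. By \eqref{ford},
\begin{equation}\label{crude}
\sum_{v\in\cV,\ v\le x}1/v\ll\exp(O(\log^2t)).
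\end{equation}
Let $\lambda=1/(\rho F'(\rho))=0.3234\ldots$. By \cite[Lemma 3.7]{F},
$|g_j-\lambda\rho^{-j}|\le5$. Direct calculation gives
$0.311<\rho^jg_j<0.324$ for $2\le j\le7$. Hence
\begin{equation}\label{g}
g_j=\lambda\rho^{-j}+O(1),\qquad|\rho^jg_j/\lambda-1|<0.117\quad(j\ge2).
\end{equation}

A prime $p$ is $S$-normal if $\Omega(p-1,1,S)\le2\log_2S$ and
\[
|\Omega(p-1,X,Y)-\log_2Y+\log_2X|<\sqrt{\log_2S\log_2Y}
\qquad(S\le X<Y\le p-1).
\]
By \cite[Lemma 2.6]{F}, the number of primes $p\le y$ that are not
$S$-normal is
\begin{equation}\label{normal}
\ll y(\log_2y)^5(\log y)^{-1}(\log S)^{-1/6}.
\end{equation}
By \cite[Lemma 2.2]{F}, only $O(x/\log^2x)$ integers $v\le x$ have
$\Omega(v)>10t$.

Divide $[0,\infty)$ into consecutive half-open intervals $I_2,I_3,I_5,\ldots$,
where $I_p$ has length $1/(p-1)$. Let $p(u)$ be the prime with $u\in I_p$,
and put $y_k=p(k)$. For an integer $k\ge1$, we say that $p$ lies in
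\emph{cell} $k$ if $I_p$ meets $[k-1,k)$. Then $p\le y_k$ and
$\log_2p=k+O(1)$. The \emph{random prime} from cell $k$ is $p(u)$, with
$u$ uniform in $[k-1,k)$.

For a decreasing sequence $U=(u_0,u_1,\ldots)$ which is eventually zero,
let
\[
\ell(U)=-u_0+\sum_{j\ge1}a_ju_j=\int_0^\infty h(\#\{j:u_j>y\})\,dy .
\]
Deleting terms other than $u_0$ does not increase $\ell$. For a list $K$ of
$L$ cells, let $|K|$ be the sum of its entries and let
$N_K(q)=\#\{k\in K:y_k\ge q\}$. Let $T_K$ be the completely multiplicative
function with $T_K(q)=N_K(q)$. By Mertens' theorem,
\begin{equation}\label{mertens}
\begin{gathered}
\sum_q\frac{N_K(q)}q=|K|+O(L),\\
\sum_q\frac{N_K(q)\log N_K(q)}q=|K|+\ell(K)+O(L\log2L).
\end{gathered}
\end{equation}

\begin{lem}\label{moment}
Let $\mathbf p$ be the random prime from cell $k$, and let
$|w(q)|\le w_0\le1$. Then
\[
\log\EE\exp\Big(\sum_{q\mid\mathbf p-1}w(q)\Big)\le
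\sum_{q\le y_k}\frac{w(q)}q+O\Big(w_0+\sum_{q\le y_k}\frac{w(q)^2}q\Big).
\]
\end{lem}

\begin{proof}
Put $X=\sum_{q\mid\mathbf p-1}w(q)-\sum_{q\le y_k}w(q)/q$ and
$s^2=w_0^2+\sum_{q\le y_k}w(q)^2/q$. For multiplicative $f$ with
$0\le f(q^a)\le e$, Pollack \cite[Theorem 1.1 and Corollary 1.2]{Pol}
gives, uniformly,
\[
\sum_{p\le y}f(p-1)\ll\frac y{\log y}\exp\Big(\sum_{q\le y}\frac{f(q)-1}q\Big).
\]
Partial summation yields $\EE e^X\ll e^{O(s^2)}$, which suffices if
$s\ge1/2$. If $s<1/2$, the same bound for $\pm w/s$ gives
$\EE e^{|X|/s}\ll1$, and so $\EE e^X\le1+\EE X+O(s^2)$. Finally
$\EE X\ll w_0$. This follows from the Bombieri--Vinogradov theorem for
$q\le\mathbf p^{1/3}$, since $\mathbf p-1$ has at most two larger prime
factors.
\end{proof}

The next lemma is a variant of the collision estimates in \cite{MP} and
\cite[Lemma 5.1]{F}. It needs no spacing between the primes, which is
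essential in Section 6.

\begin{lem}\label{collision}
Let $K=(k_j)$ and $K'=(k'_j)$ be lists of at most $L$ cells, and let $k$ be
the largest entry in either list. Let $Q\ge Q_0+\log(Lk)$, where $Q_0$ is a
large absolute constant, and put $Y=\exp\exp(Q/3)$. Consider solutions of
\[
v=\prod_jm_j=\prod_jm'_j,\qquad1\le m_j\le y_{k_j},\quad1\le m'_j\le y_{k'_j},
\]
and call a factor large if its cell exceeds $Q$. Require that
\begin{enumerate}
\item[(i)] for each large factor $m$, the number $m+1$ is a prime in the
prescribed cell and $\Omega(m)\le e^{Q/2}$, and no two large factors are equal;
\item[(ii)] $q^2\nmid v$ for $q>Y$;
\item[(iii)] $T_K(v)\le He^{|K|}$.
\end{enumerate}
Then at most $HXe^{-k+O(LQ)}$ solutions have $v\le X$. The sum of $1/v$
over all solutions is at most $He^{O(LQ)}$.
\end{lem}

\begin{proof}
Call $q=P^+(m)$ the pivot of a large factor $m$. If the cell of $m$ is $l$,
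then $\log q\gg e^{l-Q/2}$. So $q>Y$, and $q$ divides exactly one factor on
each side, exactly once. Let $q_1>\cdots>q_s$ be the distinct pivots. For
each of them, fix the two factors that it divides and those of which it is
the pivot. There are $e^{O(L\log2L)}$ such patterns. Divide out all the
pivots, and fix the remaining factors $\tilde m_j,\tilde m'_j$, with common
product $\tilde v$.

We sum over $q_1$, then over $q_2$, and so on. A factor with pivot $q_i$ has
the form $aq_i$, where $a$ depends only on the fixed data and on
$q_{i+1},\ldots,q_s$. So $q_i$ is subject to $\nu\in\{1,2\}$ conditions
that $aq_i+1$ be prime, with distinct values $a\le y_k$. By the upper bound
sieve \cite{HR}, \cite[Lemma 2.5]{F}, there are
$O(k^3w/(\log w)^{1+\nu})$ such primes $q_i\le w$. For $i\ge2$ it follows
that $\sum1/q_i\le e^{O(Q)}\prod e^{-l}$, where $l$ runs over the cells of
the factors with pivot $q_i$. Since $\log q_1\gg e^{k-Q/2}$, the number of
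$q_1$ is at most
\[
\frac{X}{\tilde vq_2\cdots q_s}\,e^{-k+O(Q)}\prod e^{-l}.
\]
Each large factor contributes $e^{-l}$ once, and the other cells have sum
at most $2LQ$. The number of solutions is therefore at most
\[
Xe^{-k-|K|-|K'|+O(LQ)}\sum_{(\tilde m_j),(\tilde m'_j)}1/\tilde v .
\]
This is also true when there are no large factors. Given $(\tilde m'_j)$,
there are at most $T_K(\tilde v)\le He^{|K|}$ choices of $(\tilde m_j)$.
Also $\sum\prod1/\tilde m'_j\le e^{|K'|+O(L)}$. This proves the first
claim. The second follows by partial summation, since
$\log v\ll Le^k$.
\end{proof}

\section{Removing the largest prime}

Fix $\eps=10^{-4}$. Let $u(n)=\log(1+\log\phi(n))$. Write $n_j$ for $n$
with its $j$ largest prime factors removed, counted with multiplicity, and
put
\begin{gather*}
U(n)=(u(n_0),u(n_1),\ldots),\qquad D(U)=\sum_{j\ge0}a_{j+1}u_j,\\
D(n)=D(U(n)),\qquad D^+(n)=\max(D(n),u(n)).
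\end{gather*}
A \emph{pair} $(p,n)$ consists of $n\ge1$ and a prime $p>P^+(n)$. Its value
is $v=\phi(pn)$, and its level is $u=u(pn)$. Let
$\Delta=\Delta(u)=1+u^{1/2+\eps}$. The pair is \emph{safe} if
$D^+(n)\le u-\Delta$. It is \emph{marginal} if $|u-D^+(n)|<\Delta$ and
$u^\eps\log p\ge\log v$. A safe pair has $p>\phi(n)+1$, and hence
$A(v)\ge A(\phi(n))$.

\begin{lem}\label{step}
{\rm(a)} Apart from $O(x/(t^2\log x))$ totients $v\le x$, every preimage of
$v$ is $pn$ for a safe or marginal pair with $A(v)\ge A(\phi(n))$.

{\rm(b)} The safe pairs with $v\le x$ and $A(v)\ne A(\phi(n))$ give
$O(x/(t^2\log x))$ distinct couples $(p,\phi(n))$.
\end{lem}

\begin{proof}
We may assume that $x$ is large and $v>\sqrt x$, so that $u=t+O(1)$. Put
\[
\eta=\eps/10,\quad\log_2S=t^\eta,\quad Q=t^{2\eta},\quad J=t^{3\eta},\quad
Y=\exp\exp(Q/3).
\]

\emph{Step 1.} Call a totient $d\le x$ bad if some preimage has a prime
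factor that is not $S$-normal, or is divisible by $q^2$ with $q>Y$, or has
more than $J$ prime factors. We claim that
\begin{equation}\label{bad}
\sum_{d\text{ bad}}1/d\ll\exp(-t^\eta/8).
\end{equation}
By \eqref{crude}, it suffices to write $d=md'$ with $d'\in\cV$ and $m$ in a
set of reciprocal sum $O(\exp(-t^\eta/7))$. In the first two cases take
$m=\phi(q^a)$, where $q^a$ is the offending prime power, and use
\eqref{normal} in the first.

Suppose that only the third case holds. Let $b$ be the part of the preimage
composed of primes with $\log_2q\le Q$. If $\Omega(b)>J/2$, take
$m=\phi(b)$. Weighting by $(3/2)^{\Omega(b)}$ gives
$\sum1/\phi(b)\ll(2/3)^{J/2}e^{3Q/2}$. Otherwise four distinct prime
factors have double logarithm in $[R,2R]$, for some $R=2^iQ$. Let $m$ be
the totient of their product. By normality,
$\Omega(m,S,\exp e^R)\ge(4-o(1))R$. Since
\[
\sum_{P^+(m)\le\exp e^{2R}}4^{\Omega(m,S,\exp e^R)}/m\ll e^{5R}
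\]
and $4\log4>5.5$, these $m$ have reciprocal sum $O(e^{-R/2})$. This proves
\eqref{bad}.

\emph{Step 2.} Call a pair regular if $p\ge x^{1/(20t)}$, $p$ is
$S$-normal, $\phi(n)$ is not bad, and $q^2\nmid v$ for $q>Y$. Consider the
couples $(p,\phi(n))$ with $p\ge x^{1/(20t)}$ that come from irregular
pairs. By \eqref{bad}, \eqref{normal} and \eqref{crude}, their number is
\[
\ll\frac{x}{\log x}\exp(-t^\eta/9)+\sum_{q>Y}\ \sum_{v\le x,\ q^2\mid v}\tau(v)
\ll\frac x{t^2\log x}.
\]
Every safe pair has $\phi(n)=x^{o(1)}$ and $p>x^{1/3}$. If
$\Omega(v)\le10t$, the largest prime factor $p$ of any preimage is at least
$P^+(v)\ge x^{1/(20t)}$. If moreover $p^2$ divides the preimage, then
$p(p-1)\mid v$, which holds for $O(x/Y)$ values. Thus, outside an acceptable
set $\mathcal E$ of totients, every preimage comes from a regular pair. In
(b) we may also restrict to regular pairs.

For a regular pair, no preimage of $\phi(n)$ is divisible by $p$. Otherwise
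$P^+(p-1)^2\mid v$, whereas $P^+(p-1)>Y$ by normality. Hence
$A(v)\ge A(\phi(n))$. Also $\log v\le(J+1)\log p$.

Let $p=p_0>p_1\ge\cdots$ be the prime factors of $pn$, and let $K=(k_j)$
list their least cells. Write $v=\prod m_j$ with $m_j\in\{p_j-1,p_j\}$.
Normality gives $\Omega(m_j,1,y_k)=\min(k,k_j)+O(t^{1/2+\eta})$ for all
$k$. For a set $I$ of indices, with list of cells $K_I$, it follows that
\begin{equation}\label{like}
\log T_{K_I}\Big(\prod_{j\in I}m_j\Big)=|K_I|+\ell(K_I)+O(t^{1/2+5\eta}).
\end{equation}
This remains true if primes $q\le Y$ are ignored on the left. The entries of
$U(pn)$ are $k_j+O(\log J)$, so $\ell(K)=D(n)-u+O(J\log^2J)$. Both error
terms are $o(\Delta)$. There are $e^{O(J\log t)}=e^{o(\Delta)}$ possible
lists $K$.

\emph{Step 3.} If a regular pair is neither safe nor marginal, then
$\ell(K)\ge\Delta/2$. Let $T^*$ be $T_K$ with its values at primes
$q\le Y$ replaced by $1$. By \eqref{like}, $T^*(v)\ge e^{|K|+\Delta/3}$.
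Summing first over the largest prime factor and using \eqref{mertens}, we
get
\[
\sum_{\substack{v\le x\\P^+(v)\ge x^{1/(20t)}}}T^*(v)
\ll\frac{tJx}{\log x}\sum_{v'}\frac{T^*(v')}{v'}
\ll\frac x{\log x}\,e^{|K|+o(\Delta)} .
\]
Summing over $K$ proves (a).

\emph{Step 4.} Let $\mathcal C$ be the set of couples $(p,\phi(n))$, from
regular safe pairs, for which some regular pair $(p',n')$ has the same
value and $p\nmid p'n'$. Regular safe couples outside $\mathcal C$ have
distinct values. If such a couple has $A(v)\ne A(\phi(n))$, then $v$ has a
preimage not divisible by $p$, and so $v\in\mathcal E$. It remains to bound
$|\mathcal C|$.

Cancel from $pn$ and $p'n'$ the product $g$ of their common primes with
least cell greater than $Q$. The set $I$ of surviving indices of $pn$
contains $0$, so $\ell(K_I)\le\ell(K)\le-\Delta+o(\Delta)$. By
\eqref{like}, Lemma \ref{collision} applies to the surviving factors with
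$H=e^{-\Delta/2}$ and $X=x/\phi(g)$. Here $e^{-k}\ll1/\log x$. Sum over the
two lists of cells, and use $\sum_g1/\phi(g)\le e^{O(J\log t)}$. This gives
$|\mathcal C|\ll xe^{-\Delta/3}/\log x$.
\end{proof}

We share the mass of each totient equally among its preimages. Let
\[
\mu^*(n)=\frac1{A(\phi(n))\phi(n)},\qquad
\mu(n)=\mu^*(n)\mathbf 1_{A(\phi(n))\in\cS}.
\]
The exceptional values in Lemma \ref{step}, counted once for each couple in
(b), have bounded reciprocal sum. So for every bounded function $H$,
\begin{equation}\label{star}
\sum_n\mu(n)H(n)=\sum_{\rm safe}\frac{\mu(n)H(pn)}{p-1}
+O\Big(\sum_{\rm marginal}\frac{\mu^*(n)|H(pn)|}{p-1}+\sup|H|\Big).
\end{equation}
Fix $n$. For $u\ge u(n)+1$ we have $\log_2p=u+O(1)$. Therefore, for any
interval $I\subset[u(n)+1,\infty)$,
\begin{equation}\label{lebesgue}
\sum_{p:\ u(pn)\in I}\frac1{p-1}=|I|+O(1).
\end{equation}
For marginal pairs $\log_2p=u+O(\log(u+2))$, so their reciprocal sum is
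$O(\Delta(D^+(n)))$.

\section{The functional equation}

A linear form $\La(U)=\sum_{j\ge0}w_ju_j$ is \emph{standard} if
$w_j\asymp a_{j+1}$. We write $\La(n)=\La(U(n))$. Implied constants may
depend on those in the relation $w_j\asymp a_{j+1}$, but never on $\cS$.
Define the shift $\La'$ by
\[
\La(u,u_0,u_1,\ldots)=w_0\,(u-D(U))+\La'(U).
\]
Its coefficients are $w_{j+1}+w_0a_{j+1}$. Let $\La^{(m)}$ be the $m$th
shift, and let $c_m$ be its first coefficient. By induction,
\[
w_j^{(m)}=w_{j+m}+\sum_{k=1}^ma_{j+k}c_{m-k},\qquad c_m=\sum_{i\le m}w_ig_{m-i}.
\]
Put $\gamma=\gamma(\La)=\lambda\sum_jw_j\rho^j$, so that
$\gamma(\La')=\gamma/\rho$. Let $E$ be the form with coefficients
$\sum_{k\ge1}\rho^ka_{j+k}$. Then $E'=E/\rho$, its first coefficient is
$1$, and $\gamma(E)=1$. By \eqref{g},
\begin{equation}\label{shift}
c_m=\gamma\rho^{-m}+O((m+1)^2),\qquad
\rho^m\La^{(m)}=\gamma E+O((m+1)^3\rho^mD),
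\end{equation}
where the second relation holds coefficientwise. The forms
$\rho^m\La^{(m)}$ are standard, uniformly in $m$. The product
$\Pi=\Pi(\La)=\prod_{m\ge0}\gamma\rho^{-m}/c_m$ converges.

Call a standard form \emph{balanced} if $\rho^mc_m\ge0.82\gamma$ for all
$m\ge1$. This property is preserved by shifts and convex combinations. By
\eqref{g}, it holds for $E$, for $D$ and for $\widetilde D=\sum a_{j+2}u_j$.
Indeed,
\begin{equation}\label{examples}
\begin{aligned}
c_m(D)&=g_{m+1},&\gamma(D)&=\lambda/\rho,\\
c_m(\widetilde D)&=g_{m+2}-a_1g_{m+1},&\gamma(\widetilde D)&=\lambda(1-a_1\rho)/\rho^2 .
\end{aligned}
\end{equation}

For $\sigma=\Re z>0$ define
\[
\Phi(z\La)=\sum_n\mu(n)e^{-z\La(n)},\qquad
\Xi(z\La)=\Phi(z\La)-\frac{\Phi(z\La')}{c_0z},
\]
and let $\Phi^*$ be the sum with $\mu^*$ in place of $\mu$. By
\eqref{crude}, for $\sigma\ll1$,
\begin{equation}\label{apriori}
\tfrac12\le\Phi^*(\sigma\La)\ll\exp(O(\log^2\sigma)).
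\end{equation}
Finally, put $G(z)=\exp(C\log^2z-\frac12\log z)$. Then $G(z/\rho)=zG(z)$
and $|G(z)|\asymp G(|z|)$. For $a\asymp1$ we have
$G(a\sigma)\asymp\sigma^{2C\log a}G(\sigma)$.

\begin{lem}\label{source}
Let $\La$ be standard and $0<\sigma\ll1$.
\begin{enumerate}
\item[(i)] $\Phi^*(\sigma\La)\ll G(\gamma\sigma)$.
\item[(ii)] If $\La$ is balanced, then
$\Xi(z\La)\ll\sigma^{0.49}(1+|z|\sigma^{-1/2})G(\gamma\sigma)$.
\item[(iii)] Let $\La$ and $\La_1$ be balanced, with the same $\gamma$, and
let $\La_1-\La=O(\eta D)$ coefficientwise. If $|z|\ll\sigma$, then
$\Xi(z\La_1)-\Xi(z\La)\ll\eta\sigma^{0.49}G(\gamma\sigma)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $H=Be^{-z\La}$, where either $B=1$, or $B/\sigma$ is a linear form with
coefficients $O(a_{j+1})$. Write $H_n(u)=H(u,U(n))$. We first show that
\begin{multline}\label{one}
\sum_n\mu(n)\Big(H(U(n))-\int_{D(n)}^\infty H_n\Big)\\
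=-\sum_n\mu(n)\int_{D(n)}^{D^+(n)}H_n
+O\big(\sigma^{-3\eps}(\sigma^{-1/2}+|z|/\sigma)\Phi^*(\sigma\La')\big).
\end{multline}
Apply \eqref{star}. Since $D^+\asymp D\asymp\La'$, the bound
\eqref{apriori} shows that the integers $n$ with $D(n)>\sigma^{-1-\eps}$
contribute $O(1+|z|)$ to the sums over $p$ and to the integrals. For the
other $n$, the marginal range has $\Delta\ll\sigma^{-1/2-2\eps}$ and
$H_n\ll\sigma^{-\eps}e^{-\sigma\La'(n)}$. This bounds both the marginal
primes and the integral from $D^+(n)$ to the first safe level. On the safe
half-line, \eqref{lebesgue} replaces the sum over $p$ by an integral, with
error
\[
\ll\sup|H_n|+\int|H_n'|\ll\sigma^{-\eps}(|z|/\sigma)e^{-\sigma\La'(n)} .
\]
This proves \eqref{one}. When $B=1$, its left side is $\Xi(z\La)$.

Take $B=1$, $z=\sigma$ and $\mu=\mu^*$. The first term on the right of
\eqref{one} is then at most zero, so
\[
\Phi^*(\sigma\La)\le(1+O(\sigma^{0.49}))\,\Phi^*(\sigma\La')/(c_0\sigma).
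\]
Iterate until $\sigma\rho^{-m}\asymp1$. By \eqref{shift},
$\prod_{i<m}(c_i\sigma)^{-1}\asymp G(\gamma\sigma)/G(\gamma\sigma\rho^{-m})$,
and (i) follows.

In general, the first term on the right of \eqref{one} involves only those
$n$ with $u(n)>D(n)$. It is therefore
$O(\sigma^{-1-\eps}\Phi^*(\sigma\La_2))$, where
\[
\La_2=\La'+\frac{(1-\eps)c_1}{1-a_1}\,(D-u_0).
\]
This form is standard, with first coefficient $\eps c_1$. If $\La$ is
balanced, then
\[
\gamma(\La_2)=\frac\gamma\rho\Big(1+\frac{(1-\eps)\lambda(1-\rho)c_1}{(1-a_1)\gamma}\Big)
\ge1.36\,\frac\gamma\rho>\gamma\rho^{-3/2}.
\]
By (i), $\Phi^*(\sigma\La_2)\ll\sigma^{3/2}G(\gamma\sigma)$ and
$\Phi^*(\sigma\La')\ll\sigma G(\gamma\sigma)$. Hence the left side of
\eqref{one} satisfies the bound in (ii), for either choice of $B$. For
(iii), differentiate $\Xi(z(\La+y(\La_1-\La)))$ with respect to
$y\in[0,1]$. The derivative is $O(\eta)$ times the left side of
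\eqref{one}, with $B=\sigma(\La_1-\La)/\eta$.
\end{proof}

\begin{lem}\label{periodic}
There is a function $\Psi$, bounded in $|\arg z|\le0.735$ and analytic in
the interior, with $\Psi(\rho z)=\Psi(z)$, such that the following holds.
For balanced $\La$ and small $\sigma$,
\[
\Phi(z\La)=O(\sigma^{0.485}G(\gamma\sigma))+
\begin{cases}
\Pi\,G(\gamma z)\Psi(\gamma z)&\text{if }|\Im z|\le0.9\sigma,\\
0&\text{if }0.9\sigma<|\Im z|\le\sigma^{1/2}.
\end{cases}
\]
\end{lem}

\begin{proof}
In the sector we have $\sigma/|z|\ge\cos0.735>\rho^{0.489}$. The sector
contains the region $|\Im z|\le0.9\sigma$. Since
\[
\frac{\Phi(zE)}{G(z)}-\frac{\Phi(zE/\rho)}{G(z/\rho)}=\frac{\Xi(zE)}{G(z)}
\ll\frac{\sigma^{0.49}G(\sigma)}{|G(z)|}\ll\sigma^{0.001},
\]
the limit $\Psi(z)=\lim_m\Phi(\rho^mzE)/G(\rho^mz)$ exists locally
uniformly. Replacing $z$ by $\rho z$ multiplies the middle bound by
$\rho^{0.49}|z|/\sigma<\rho^{0.001}$. Summing the geometric tail gives
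\begin{equation}\label{Ecase}
\Phi(zE)=G(z)\Psi(z)+O(\sigma^{0.49}G(\sigma)).
\end{equation}

For general $\La$, let $\zeta_m=\gamma\sigma\rho^{-m}$, choose $m_0$ with
$\zeta_{m_0}\asymp1$, and put $\pi_m=\prod_{i<m}(c_iz)^{-1}$. Then
\begin{equation}\label{expand}
\Phi(z\La)=\sum_{m<m_0}\pi_m\Xi(z\La^{(m)})+\pi_{m_0}\Phi(z\La^{(m_0)}),
\end{equation}
and $|\pi_m|G(\zeta_m)\asymp(\sigma/|z|)^mG(\gamma\sigma)$. Suppose that
$|\Im z|\le0.9\sigma$. Subtract $\Pi$ times the corresponding expansion for
$\gamma E$. By \eqref{shift}, the prefactors agree up to a factor
$1+O((m+1)^2\rho^m)$. Lemma \ref{source}(iii) compares the terms with
$m<m_0$, and the mean value theorem compares the last terms. The difference
is
\[
\ll G(\gamma\sigma)\sum_{m\le m_0}(m+1)^3\rho^m\zeta_m^{0.49}
\ll\sigma^{0.49}G(\gamma\sigma).
\]
With \eqref{Ecase}, this proves the first case.

In the second case, $\sigma/|z|\le1.81^{-1/2}<\rho^{0.485}$. By Lemma
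\ref{source}(ii), the term $m=0$ of \eqref{expand} is
$O(\sigma^{0.49}G(\gamma\sigma))$. The term of index $m\ge1$ is
$O((\sigma/|z|)^{m-1}\zeta_m^{0.49}G(\gamma\sigma))$. Their sum is
$O(\sigma^{0.485}G(\gamma\sigma))$.
\end{proof}

\begin{lem}\label{invert}
Let $\La$ be balanced, $j\in\{0,1\}$, $\sigma\asymp(\log t)/t$ and
$t'=t+O(t^{0.51})$. Then
\begin{multline*}
\sum_{\La(n)\le t'}\mu(n)(t'-\La(n))^j=\frac\Pi{2\pi i}
\int_{\sigma(1-0.9i)}^{\sigma(1+0.9i)}G(\gamma z)\Psi(\gamma z)\frac{e^{tz}\,dz}{z^{j+1}}\\
+O(t^{-0.484}\sigma^{-j}G(\gamma\sigma)e^{\sigma t}).
\end{multline*}
\end{lem}

\begin{proof}
Let $\chi$ be a smooth probability density supported in $[0,1]$, and let
$\hat\chi(w)=\int e^{wy}\chi(y)\,dy$. The left side is nondecreasing in
$t'$. It therefore lies between the two averages
\[
\frac1{2\pi i}\int_{\Re z=\sigma}\Phi(z\La)e^{t'z}\hat\chi(\pm t^{0.51}z)\frac{dz}{z^{j+1}} .
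\]
The range $|\Im z|>\sigma^{1/2}$ is negligible, by Lemma \ref{source}(i) and
the rapid decay of $\hat\chi$. Elsewhere apply Lemma \ref{periodic}. On the
central segment, $e^{(t'-t)z}\hat\chi(\pm t^{0.51}z)=1+O(t^{0.51}\sigma)$.
\end{proof}

\section{The asymptotic formula for $V_\cS(x)$}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Let $\gamma=\gamma(D)$ and $\Pi=\Pi(D)$, and define
\[
P_\cS(\theta)=\Pi\,G(\gamma)\Psi(\gamma\rho^\theta).
\]
This function has period $1$, and it is analytic for $|\Im\theta|<1.2$
because $2C\cdot0.735>1.2$. Since $\kappa=2C\log\gamma-3/2$, the integral in
Lemma \ref{invert}, for $\La=D$, $j=0$ and $\sigma=\rho^\theta=\theta/t$,
is exactly $W_\cS(t)$. The substitution $z=\sigma(1+iy)$ gives
\begin{multline*}
W_\cS(t)=\frac{\sigma^{\kappa+1}e^{\theta+\theta^2/4C}}{2\pi}
\int_{-0.9}^{0.9}e^{\theta(iy-\log(1+iy))}\\
\times e^{C\log^2(1+iy)}(1+iy)^\kappa P_\cS(\theta-2C\log(1+iy))\,dy .
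\end{multline*}
By Laplace's method and Stirling's formula,
\begin{equation}\label{saddle}
W_\cS(t)=Z(t)(P_\cS(\theta)+O(1/\theta)),\qquad
G(\gamma\sigma)e^{\sigma t}\asymp\sqrt\theta\,Z(t).
\end{equation}
Thus, for $t'=t+O(t^{0.51})$,
\begin{equation}\label{first}
\sum_{D(n)\le t'}\mu(n)=W_\cS(t)+O(t^{-0.483}Z(t)).
\end{equation}

Next we count the integers with $D(n)\le t'<u(n)$, using \eqref{star}. A
pair of level $u$ has $D(pn)=a_1u+\widetilde D(n)$. If $D(pn)\le t'<u$,
then
\[
D^+(n)\le\widetilde D(n)/a_2<(1-a_1)t'/a_2<0.7t',
\]
so the pair is safe. By \eqref{lebesgue},
\[
\sum_{D(n)\le t'<u(n)}\mu(n)=\sum_{\widetilde D(n)\le(1-a_1)t'}\mu(n)
\Big(\frac{(1-a_1)t'-\widetilde D(n)}{a_1}+O(1)\Big)+O(1).
\]
Apply Lemma \ref{invert} to $\widetilde D$ at $(1-a_1)t$, on the line
$\Re z=\rho^{\theta(t/\alpha)}/(1-a_1\rho)$. Put $w=(1-a_1\rho)z$. Then
$\gamma(\widetilde D)z=\gamma w/\rho$ and $(1-a_1)tz=tw/\alpha$. Since
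$G(\gamma w/\rho)=\gamma wG(\gamma w)$, the main term is
\[
\frac{\gamma(1-a_1\rho)\Pi(\widetilde D)}{a_1\Pi}\,W_\cS(t/\alpha)
=\mathfrak c\,W_\cS(t/\alpha),
\]
by \eqref{examples}. The errors, including the terms $O(1)$, which are
bounded by the case $j=0$, amount to $O(t^{-0.483}Z(t))$. Subtracting from
\eqref{first}, we obtain
\begin{equation}\label{both}
\sum_{D^+(n)\le t'}\mu(n)=W_\cS(t)-\mathfrak c\,W_\cS(t/\alpha)+O(t^{-0.483}Z(t)).
\end{equation}

Finally, $V_\cS(x)=\sum_{\phi(n)\le x}\phi(n)\mu(n)$. Apply Lemma
\ref{step}, discard the values $v\le\sqrt x$, and let $\Delta=\Delta(t)$.
If $D^+(n)\le t-2\Delta$, then all pairs $(p,n)$ with $\sqrt x<v\le x$ are
safe. By the prime number theorem, their number is
$(1+O(1/t))x/(\phi(n)\log x)$. Any other $n$ that occurs in a safe or
marginal pair has $|D^+(n)-t|\le2\Delta$, and it occurs with
$O(t^\eps x/(\phi(n)\log x))$ primes. Such $n$ have total $\mu^*$-mass
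$O(t^{-0.483}Z(t))$, by \eqref{both} with $\cS=\mathbb N$. So \eqref{both}
gives the first formula of Theorem \ref{T2}.

We have $Z(t/\alpha)=t^{-2C\log\alpha+o(1)}Z(t)$. The formula of Theorem
\ref{T1} now follows from \eqref{saddle}. The function $P$ is positive by
\eqref{ford} and periodicity, and the second formula of Theorem \ref{T2}
follows.
\end{proof}

\section{The oscillation of $V_k(x)/V(x)$}

For $0<\beta\le1$ and $z>0$ let
\[
\cM(\beta,z)=\sum_{v\in\cV}\frac{A(v)^{1-\beta}}{v(1+\log v)^z}
=\sum_n\frac{A(\phi(n))^{-\beta}e^{-zu(n)}}{\phi(n)} .
\]
For small $\beta$, define $M$ by $\beta M\log M=1$, and put
\[
\Theta(\beta)=\beta^{-2}\sum_{J\ge3}\ \prod_{j=3}^J\frac1{\beta h(j)} .
\]
Since $\beta h(j)\sim j/M$ for $j\asymp M$, we have $\log\Theta(\beta)\ll M$.
Moreover, the terms with $J\notin[M/2,2M]$ form a proportion $e^{-cM}$ at
most of the sum, for some $c>0$.

\begin{lem}\label{weighted}
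Let $\psi$ lie in a fixed compact subinterval of $(1-\rho,(1-\rho)/\rho)$.
Put
\[
z=\psi\beta/g_m,\qquad\beta_k=zg_{m-k}\quad(1\le k\le m),\qquad
\nu=\psi\rho/(1-\rho)^2 .
\]
As $\beta\to0$, uniformly in $\psi$ and in $m\ge m_0(\beta)$,
\[
\cM(\beta,z)=\Theta(\beta)M^{-\nu+o(1)}\prod_{k=1}^m\beta_k^{-1}.
\]
\end{lem}

The proof occupies the next three subsections. Implied constants may depend
on the compact interval.

\subsection{Coordinates}
Consider real sequences
\[
x_m\ge\cdots\ge x_1\ge x_0\ge\cdots\ge x_{1-J}>x_{-J}=0,\qquad J\le J_0:=\lceil3M\rceil.
\]
We call the index $k$ a height. Let $\mathbf p_k$ be independent random
primes from the cells $\lceil x_k\rceil$. For any function $f\ge0$ on the
squarefree integers with $m+J$ prime factors,
\begin{equation}\label{transport}
\sum_n\frac{f(n)}{\phi(n)}=\int\EE f\Big(\prod_k\mathbf p_k\Big)\,d\mathbf x,
\end{equation}
where $f$ is zero if two primes coincide. Indeed, the formula holds with
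$p(x_k)$ in place of $\mathbf p_k$, and by symmetry we may average over
unit cubes.

Let $\ell_k=\ell(x_k,x_{k-1},\ldots)$. Let $K_k$ be the list of cells at
heights at most $k$, and $L_k=J+k$ its length. Put
$v_k=\prod_{i\le k}(\mathbf p_i-1)$. Note that
$\ell(K_k)=\ell_k+O(L_k\log2L_k)$. As new variables we use
\[
\delta_j=x_{1-j}-x_{-j}\quad(1\le j\le J),\qquad s_k=\ell_0-\ell_k\quad(1\le k\le m).
\]
This change has Jacobian $1$. We have $\ell_0=\sum_j\delta_jh(j)$. If
\[
d_k=\sum_j\delta_j\big(h(j+k)-h(j)-h(k)\big),
\]
then $x_k-\sum_{i<k}a_ix_{k-i}=s_k+d_k$, with $i\ge1$ in the sum. Hence
\begin{equation}\label{xk}
x_k=\sum_{i=1}^kg_{k-i}(s_i+d_i)\qquad(1\le k\le m).
\end{equation}
The $d_k$ are positive and increasing, and
$d_k\ll k\sum_j\delta_j\log(j+1)$. By \eqref{xk},
\begin{equation}\label{linear}
zx_m+\beta\ell_0=\sum_k\beta_ks_k+\sum_jr_j\delta_j,
\end{equation}
where
\[
r_j=\beta h(j)+\sum_k\beta_k\big(h(j+k)-h(j)-h(k)\big).
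\]

We have $\beta_k\asymp\beta\rho^k$. As $m\to\infty$,
\[
\frac1\beta\sum\beta_k\to\frac{\psi\rho}{1-\rho}<1,\qquad
\frac{r_1}\beta\to\frac\psi{1-\rho}-1>0,\qquad\frac1\beta\sum k\beta_k\to\nu .
\]
So the $r_j$ increase with $j$, and for $j\le J_0$ and $m\ge m_0(\beta)$,
\[
r_j=\beta(h(j)+\nu\log j+O(1))\asymp\beta j\log(j+1).
\]
It follows that $\prod_{j=3}^Jr_j/(\beta h(j))=J^\nu(\log J)^{O(1)}$.
Therefore
\begin{equation}\label{cluster}
\sum_J\ \prod_{j\le J}r_j^{-1}=\Theta(\beta)M^{-\nu+o(1)},
\end{equation}
whether the sum is over $J\le J_0$ or over $M/2\le J\le2M$.

\subsection{The upper bound}
From each $n$, select the largest primes that divide it exactly once,
stopping after $m+J_0$ of them. Let $f$ be the remaining cofactor. If fewer
than $m+J_0$ primes are selected, then $f$ is squarefull and
$\sum1/\phi(f)\ll1$. Otherwise, given the cells,
$\sum1/\phi(f)\ll e^{\delta_{J_0}}$. Also $u(n)\ge x_m-O(1)$.

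Suppose that $m+J$ primes are selected, where $J\ge1$. We use
\eqref{transport}. Fix $\mathbf x$ and $f$, and write
$A=A(\phi(f\prod\mathbf p_k))$. Let $\mathbf 1$ indicate that the primes are
distinct and coprime to $f$. For $k\ge0$, let $T_k^*$ be $T_{K_k}$ with its
values at primes $q\le2L_k$ replaced by $1$. We claim that
\begin{equation}\label{entropy}
\EE\big[\mathbf 1\,T_k^*(v_k)/A\big]\le L_k!\sum_v\frac{T^*_k(v)}v
\le\exp\big(|K_k|+O(L_k\log2L_k)\big).
\end{equation}
To see this, condition on $a=f\prod_{i>k}\mathbf p_i$. A squarefree integer
$n'$ equals $\prod_{i\le k}\mathbf p_i$ with probability at most
$L_k!/\phi(n')$. If $n'$ is coprime to $a$, then $A$ is at least the number
of preimages of $\phi(n')$ that are coprime to $a$. This gives the first
inequality, and the second follows from \eqref{mertens}.

Let $b_0,\ldots,b_m\ge0$ have sum $b\le\beta$, with
$b_k\ll\beta\rho^{0.9k}$. By H\"older's inequality,
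\[
\EE[\mathbf 1A^{-\beta}]\le\prod_k\big(\EE[\mathbf 1\,T_k^*(v_k)/A]\big)^{b_k}
\Big(\EE\prod_kT_k^*(v_k)^{-b_k/(1-b)}\Big)^{1-b}.
\]
The last expectation factors over the primes $\mathbf p_i$. Apply Lemma
\ref{moment} to $\mathbf p_i$ with
\[
w_i(q)=-\frac1{1-b}\sum_{k\ge\max(i,0)}b_k\log T^*_k(q)
\qquad(q\le y_{\lceil x_i\rceil}).
\]
This is permitted because $w_i\ll\beta\log M$, and ignoring repeated prime
factors of $\mathbf p_i-1$ only increases the expectation. By
\eqref{mertens}, the linear terms, multiplied by $1-b$, have sum
\[
-\sum_kb_k\big(|K_k|+\ell_k+O((M+k)\log(M+k)\log_2(M+k))\big).
\]
The errors here, those in \eqref{entropy}, and the terms $w_0$ of Lemma
\ref{moment} contribute $O(\log_2M)$ in all. By Cauchy's inequality and
\eqref{xk}, the quadratic terms have sum
\begin{align*}
&\ll\beta^2\sum_{k\ge0}\rho^{1.7k}\sum_{i\le k}(x_i+1)\log^2(k-i+2)\\
&\ll1+\beta^2\sum_{k\ge1}\rho^{1.6k}|s_k|+\beta^2\sum_j\delta_j\,j\log^2(j+1).
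\end{align*}
Consequently
\begin{multline}\label{holder}
\EE[\mathbf 1A^{-\beta}]\le M^{o(1)}\exp\Big(-\sum_kb_k\ell_k\\
+O\Big(\beta\sum_k\rho^{0.6k}\beta_k|s_k|+\frac1M\sum_jr_j\delta_j\Big)\Big).
\end{multline}

Fix a small constant $c>0$. For $k\ge1$, take
$b_k=\beta_k(1+c\rho^{-k/10})$ if $s_k<0$, and $b_k=0$ otherwise. Take
$b_0=\beta-\sum_{k\ge1}b_k$, which is nonnegative if $c$ is small enough.
Write $s^\pm=\max(\pm s,0)$. By \eqref{linear},
\[
zx_m+\sum_kb_k\ell_k=\sum_jr_j\delta_j+\sum_k\beta_k\big(s_k^++c\rho^{-k/10}s_k^-\big).
\]
Multiply \eqref{holder} by $e^{-zx_m}$, and integrate over all
$\delta_j\ge0$ and all real $s_k$. The variable $s_k$ gives
$\beta_k^{-1}(1+O(\rho^{k/10}))$, and $\delta_j$ gives
$r_j^{-1}(1+O(1/M))$. Since $r_{J_0}=3+o(1)$, the factor $e^{\delta_{J_0}}$
costs only a constant. By \eqref{cluster}, the total is acceptable.

If only $L\le m$ primes are selected, place them at the top $L$ heights.
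Put $x_k=b_k=0$ for $k\le m-L$. Then $\ell_0$ and the $\delta_j$ vanish,
and the same calculation gives $M^{o(1)}\prod_{k>m-L}\beta_k^{-1}$. The sum
over $L$ is at most $M^{o(1)}\prod_k\beta_k^{-1}$. This completes the upper
bound.

\subsection{The lower bound}
Let $B=(\log M)^{0.8}$ and $R=M(\log M)^{7/4}$, and let $M/2\le J\le2M$.
For $\xi_k,\xi'_j\ge0$ put
\[
s_k=\rho^{-0.9k}R+\frac{\xi_k}{\beta_k},\qquad
\delta_j=\frac{\xi'_j}{r_j}+\frac B\beta\mathbf 1_{j=1}+B\,\mathbf 1_{j=J}.
\]
On this region, the measure
$\exp(-\sum\beta_ks_k-\sum r_j\delta_j)\,d\mathbf s\,d\boldsymbol\delta$ has
total mass
\begin{equation}\label{mass}
e^{-O(B)}\prod_k\beta_k^{-1}\prod_jr_j^{-1}.
\end{equation}
After normalization, the $\xi_k$ and $\xi'_j$ are independent exponential
variables of mean $1$. By Markov's inequality and the law of large numbers,
at least half of the mass satisfies, for all $k$,
\[
\sum_jj\delta_j\ll M^2,\quad\delta_1+\delta_2\ll\frac B\beta,\quad
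\xi_k\le\sqrt B+\sqrt k,\quad\sum_{i<k}\xi_i\ge\frac k2-\sqrt B .
\]
We keep only these points.

The corresponding $x_k$ are in the correct order. First,
$x_1\ge d_1\ge x_0$. Next, $d_1\ge B/\beta$, and
$g_i-g_{i-1}\gg\rho^{-i}$ for $i\ge2$, by \eqref{g}. So for $k\ge2$,
\eqref{xk} gives, with some $c>0$,
\[
x_k-x_{k-1}\ge-s_{k-1}+\frac{c\rho^{-k}}\beta\Big(B+\sum_{i\le k-2}\xi_i\Big).
\]
This is positive, since $\beta\rho^ks_{k-1}\ll\beta R+\sqrt B+\sqrt k=o(B+k)$.
Formula \eqref{xk} also gives
\[
M\rho^{-k}\ll x_k\ll k^2M^2\rho^{-k}\quad(k\ge1),\qquad|K_k|\ll M^2\rho^{-1.1k^+},
\]
where $k^+=\max(k,0)$. The function $h$ increases on $[1,\infty)$, and
$h(3)>0$. Hence
\begin{equation}\label{low}
\max(0,\ell_k)\le\ell_0+\delta_1+\delta_2\le\ell_0+O(B/\beta)\qquad(k\le0).
\end{equation}

Fix a large constant $C_0$. Let $\cG$ be the set of squarefree integers
which, for every $l\ge1$, have at most $C_0(M+\log l)$ prime factors
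$p\le y_l$, each with $\Omega(p-1)\le(M+l)^4$. Let $A_\cG(v)$ be the number
of preimages of $v$ in $\cG$. For a set $I$ of heights, with list of cells
$K_I$, put
\[
X_I=\log T_{K_I}\Big(\prod_{i\in I}(\mathbf p_i-1)\Big)-|K_I| .
\]
Fix one of our points $\mathbf x$. We claim that, with probability at least
$1/2$, the following hold for all heights $k$.
\begin{enumerate}
\item The primes are distinct and $n=\prod\mathbf p_i\in\cG$.
\item $q^2\nmid v_k$ for $q>\exp((M+x_k)^3)$.
\item $\omega(\mathbf p_k-1)\ge\frac34\lceil x_k\rceil$ if $x_k\ge C_0\log M$.
\item $\sum_{i\le k}(\Omega-\omega)(\mathbf p_i-1)\ll M\rho^{-0.1k^+}$.
\item $X_I\le\ell_k+O(\rho^{-0.7k^+}M\log^{3/2}M)$ whenever $\max I=k$.
\end{enumerate}

Since every $x_k\ge B$, the primes are distinct with probability $1-o(1)$.
The rest of (1), and (4), follow from Markov's inequality and the standard
bounds $\EE\,\Omega(\mathbf p_k-1)\ll x_k$ and
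$\EE(\Omega-\omega)(\mathbf p_k-1)\ll1$. For (4) it is enough to treat
$k\ge0$. For $i\le k$, the probability that $d\mid\mathbf p_i-1$ is
$O(e^{x_k}/d)$. So $q^2\mid v_k$ with probability
$O(L_k^2e^{2x_k}/q^2)$, which gives (2). Lemma \ref{moment}, with $w$ a
small negative constant, shows that (3) fails at height $k$ with
probability $O(e^{-cx_k})$.

For (5), first let $I$ consist of at most two heights together with all
heights below some point, possibly none. For each $k$ there are $O(L_k^2)$
such sets. Apply Lemma \ref{moment} with
\[
w=\tau\log N_{K_I},\qquad\tau=\rho^{0.6k^+}/(M\sqrt{\log M}).
\]
Its error terms have sum $O(\log M)$. By \eqref{mertens}, outside an event
of probability $(M+k^+)^{-6}$,
\[
\sum_{i\in I}\ \sum_{q\mid\mathbf p_i-1}\log N_{K_I}(q)\le|K_I|+\ell(K_I)
+O\big(\tau^{-1}\log(M+k^+)\big).
\]
Since $\ell(K_I)\le\ell(K_k)$, this and (4) give (5) for all these sets.
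Now let $I$ be any set with at least three elements. Form $I^+$ by
adjoining all heights below its third largest element. For an adjoined
height $i$ and $q\mid\mathbf p_i-1$, we have $N_{K_{I^+}}(q)\ge4$. As
$\frac34\log4>1$, property (3) gives
\[
X_{I^+}-X_I\ge\sum_{i\in I^+\setminus I}\big(\omega(\mathbf p_i-1)\log4-\lceil x_i\rceil\big)
\ge-O(L_k\log M).
\]
This proves the claim. Let $\mathcal E$ be the event that (1)--(5) hold.

Suppose that $\mathcal E$ holds, $n'\in\cG$ and $\phi(n')=\phi(n)$. Let $I$
be the set of heights $i$ with $\mathbf p_i\nmid n'$. If $I$ is empty, then
$n'\in\{n,2n\}$. Otherwise let $k=\max I$, and cancel the common primes.
The remaining primes of $n'$ lie in cells at most $x_k+O(\log2L_k)$. By the
definition of $\cG$, there are $O(M+k^+)$ of them. Lemma \ref{collision}
now applies with $Q=10\log(M+x_k)$, and with $\log H$ equal to the bound in
(5). Prescribed primes $p_i$, for $i\in I$, occur with probability at most
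$\prod1/(p_i-1)$. The factor $e^{O(LQ)}$ in the lemma, and the number of
choices for $I$ and for the second list of cells, are both
\[
\exp\big(O((M+k^+)(\log M+k^+))\big).
\]
Therefore
\[
\EE[\mathbf 1_{\mathcal E}A_\cG(\phi(n))]\le2+\sum_k
\exp\big(\ell_k+O(\rho^{-0.7k^+}M\log^{3/2}M)\big)\le e^{\ell_0+O(B/\beta)} .
\]
In the last step we used \eqref{low} for $k\le0$, and
$\ell_k\le\ell_0-\rho^{-0.9k}R$ for $k\ge1$. By Markov's inequality,
\[
\EE[\mathbf 1_{\mathcal E}A_\cG(\phi(n))^{-\beta}]\ge e^{-\beta\ell_0-O(B)} .
\]

Since $A\ge A_\cG$ and $1-\beta>0$,
\[
\cM(\beta,z)\ge\sum_{n\in\cG}A_\cG(\phi(n))^{-\beta}e^{-zu(n)}/\phi(n).
\]
Here $zu(n)\le zx_m+O(1)$ when $m$ is large. Combine \eqref{transport},
\eqref{linear}, \eqref{mass} and \eqref{cluster}. As $B=o(\log M)$, the
lower bound follows, and Lemma \ref{weighted} is proved.\qed

\subsection{Proof of Theorem \ref{T3}}
By \eqref{ford} and \eqref{first},
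$V(x)\log x/x\asymp\sum_{D(n)\le t}\mu^*(n)$ for large $x$. Partial
summation, Lemma \ref{periodic} and the positivity of $P$ give
\[
\cM(1,z)\asymp\Phi^*(zD)/z\asymp G(\lambda z)\qquad(z\to0^+).
\]
In the notation of Lemma \ref{weighted}, we have
$\prod_k\beta_k^{-1}\asymp G(\lambda z)/G(\psi\beta)$ by \eqref{g}. Also
$G(\psi\beta)=G(\beta)M^{-2C\log\psi+o(1)}$. Hence
\begin{equation}\label{ratio}
\mathcal R(z):=\frac{\cM(\beta,z)}{\cM(1,z)}=\frac{\Theta(\beta)}{G(\beta)}M^{e(\psi)+o(1)},
\qquad e(\psi)=2C\log\psi-\frac{\psi\rho}{(1-\rho)^2}.
\end{equation}
The point $\psi_1=2C(1-\rho)^2/\rho=0.63\ldots$ lies in the permitted
interval, and
\[
e(\psi_1)-e(1-\rho)=2C\log\frac{2C(1-\rho)}\rho-2C+\frac\rho{1-\rho}=0.0760\ldots
\]
Choose $\psi_2$ slightly larger than $1-\rho$, and let
$z_i=\psi_i\beta/g_m$. For small $\beta$ and all $m\ge m_0(\beta)$,
\begin{equation}\label{gap}
\mathcal R(z_1)\ge M^{0.075}\mathcal R(z_2),\qquad\mathcal R(z_2)\ge1 .
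\end{equation}

Let $\varpi_k(z)$ be the proportion of the sum $\cM(1,z)$ that comes from
totients of multiplicity $k$. Then
$\mathcal R(z)=\sum_kk^{1-\beta}\varpi_k(z)$. By partial summation, every
limit point of $\varpi_k(z)$ as $z\to0^+$ lies between the lower and upper
limits of $V_k(x)/V(x)$.

Apply \eqref{ratio} at the same point $z_1$, with $\rho\beta$ and $m-1$ in
place of $\beta$ and $m$. The new value of $\psi$ tends to $\psi_1$ as
$m\to\infty$. We obtain $\sum_kk^{1-\rho\beta}\varpi_k(z_1)\le e^{O(M)}$.
So if $N=\exp(C_1M/\beta)$, with $C_1$ a large constant, then
\[
\sum_{k>N}k^{1-\beta}\varpi_k(z_1)\le N^{-(1-\rho)\beta}e^{O(M)}\le1 .
\]
Suppose that the first inequality of Theorem \ref{T3} fails for every
$k>k_0$. Fix a small $\beta$, and take $m$ sufficiently large. Comparing
the finitely many terms with $k_0<k\le N$, we find that
\[
\mathcal R(z_1)\le k_0+2+(\log N)^{1/27}\mathcal R(z_2)
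\le M^{2/27+o(1)}\mathcal R(z_2).
\]
This contradicts \eqref{gap}, because $2/27<0.075$. So the first inequality
holds for infinitely many $k$. Each such $k$ occurs as a multiplicity, and
its lower limit is positive by \cite[Theorem 2]{F}.\qed

\end{document}
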